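\documentclass[a4paper,UKenglish,cleveref,numberwithinsect]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amsmath,amssymb,booktabs,algorithm}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\REF}{\mathrm{REF}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\dfc}{\mathrm{def}}
\newcommand{\mM}{\mathcal{M}}

\title{Randomized Online $k$-Taxi with a Polynomial Competitive Ratio}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
We study the (hard) online $k$-taxi problem, in which $k$ taxis carry passengers between points of a metric space and pay for the distance that they drive empty. Deterministic algorithms have a competitive ratio at least exponential in $k$. The known randomized bounds that avoid this dependence grow with the size of the metric instead.

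We show that the randomized competitive ratio is $k^{\Theta(1)}$. We give an algorithm that is $O(k^9\log^2k)$-competitive on every metric space, and a lower bound of $\Omega(k^2)$. Both results come from reductions between $k$-taxi and metrical service systems, built on the state encoding that Gan, Sun and Umboh introduced for matching with size-based delays. The main step makes this encoding succinct: one can maintain online $O(k^7)$ locations such that confining the taxis to them increases the optimal cost by a factor of only $O(k^7)$.
\end{abstract}

\section{Introduction}

A recurring question in competitive analysis is how much an online algorithm gains from randomization. For the $k$-server problem the deterministic ratio is $k$~\cite{CKZ}, while the randomized ratio is $\Omega(\log^2k)$~\cite{BCR23} and, by a recent preprint, $O(\log^2 k)$~\cite{OAI}. For traversing layered graphs of width $k$, the two ratios are $\Theta(2^k)$~\cite{FFK,CT} and $\Theta(k^2)$~\cite{BCR22,BCR23}.

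In this paper we ask the question for the $k$-taxi problem, proposed by Karloff and introduced by Fiat, Rabani and Ravid~\cite{FRR}. There are $k$ taxis in a metric space, and each request is a pair $(s,e)$ of points. Before it sees the next request, the algorithm must send a taxi to $s$, and this taxi then ends up at $e$. We consider the \emph{hard} version, where only the distance driven to $s$ is charged. It models a dispatcher of cars or elevators, who has no influence on the rides themselves and is judged by the empty runs. Requests with $s=e$ give the $k$-server problem.

\subparagraph{Competitive ratios: $k$ vs $n$.} Coester and Koutsoupias~\cite{CK} proved a lower bound of $2^k-1$ for deterministic algorithms and for memoryless randomized ones. Several randomized algorithms get around it~\cite{BBCS,BCN,GKP}, but their ratios depend on the number $n$ of points, and sometimes on the aspect ratio $\Delta$. They give no guarantee on an infinite metric such as the plane. We look for a ratio that is polynomial in $k$ and depends on nothing else.

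\subsection{Our Contributions}

All randomized bounds are against an oblivious adversary.

\begin{theorem}\label{upper}
There is a randomized algorithm for $k$-taxi whose expected cost is $O(k^9\log^2k)\cdot\OPT$ on every metric space and every request sequence.
\end{theorem}

\begin{theorem}\label{lower}
For every $k$ there is a metric space on which every randomized algorithm for $k$-taxi has competitive ratio $\Omega(k^2)$.
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Randomized ratio & Previous results & Our results\\
\midrule
Upper bound & $O(2^k\log n)$~\cite{CK} & $O(k^9\log^2k)$\\
 & $O((n\log k)^2\log n)$~\cite{BBCS} & \\
 & $2^{O(\sqrt{\log k\log\Delta})}\log_\Delta n$~\cite{BCN} & \\
 & $O(\log^3\Delta\,\log^2(nk\Delta))$~\cite{GKP} & \\
 & finite for every $k$~\cite{CHP} & \\
Lower bound & $\Omega(\log^2k)$~\cite{BCR23} & $\Omega(k^2)$\\
\bottomrule
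\end{tabular}
\caption{Bounds for $k$-taxi on general metrics.}\label{table}
\end{table}

The randomized ratio is therefore polynomial, rather than polylogarithmic or exponential. We do not determine the exponent. To our knowledge, no bound that is polynomial in $k$ and independent of the metric was known before, even on hierarchically separated trees (HSTs). \cref{table} lists the earlier bounds.

\subsection{Our Techniques}

\subparagraph{The encoding.} Gan, Sun and Umboh~\cite{GSU} reduce matching with size-based delays to a metrical task system, and back. They record the net effect of the arrivals in one vector and the net effect of the algorithm's decisions in another. The second vector is the state, and the distance between states is a min-cost matching. We apply this idea over $\mathbb Z$ instead of $\mathbb Z_2$: the state is the configuration of the taxis minus the net effect of all rides so far. Rides do not change the state, so $k$-taxi becomes a metrical service system (MSS) in one fixed normed space. In particular, configurations from different times can be compared and interpolated.

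\subparagraph{Making it succinct.} The encoding of~\cite{GSU} has one bit per point, which we cannot afford. We maintain polynomially many \emph{slots} and use one bit per slot. Any solution can be moved into the slots given by the taxis of another schedule $B$, at an additive cost of $2\cost(B)$. It thus suffices to cut the input recursively at times where we can name, online, the configuration of a cheap schedule. The difficulty is to bound the depth of the recursion independently of the input.

For this we consider the optimal cost of an interval as a function of the number of taxis. If this function has a corner at $J$, then all nearly optimal $J$-taxi schedules end close to each other. If the corner persists in subintervals, we can track one such schedule online and cut down to intervals where it disappears, however short they are. An energy-increment argument shows that the function can change noticeably only polynomially many times on average.

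\subparagraph{From exponential to polynomial.} The resulting MSS has $2^{O(k\log k)}$ feasible states per step, and its total \emph{extended cost} is $2^{O(k)}$ times its optimum. We show that every MSS has a randomized algorithm whose ratio is polylogarithmic in these two quantities (\cref{mss}).

\subsection{Related Works}

\subparagraph{$k$-taxi.} The deterministic ratio is $9$ for two taxis~\cite{CK}, and Coester and Poon~\cite{CP} showed that it is finite for three. Coester, Huang and Poon~\cite{CHP} recently obtained a ratio that depends only on $k$ on all metrics. Our proof uses a deterministic algorithm of this kind (\cref{ref}). We derive it from a lemma that we need anyway, and do not claim its existence as new. The reduction from layered graph traversal in~\cite{CK} is for deterministic algorithms; \cref{lower} is a short oblivious counterpart.

\subparagraph{Work functions.} The extended cost is due to Chrobak and Larmore~\cite{CL}. Our bound on it combines the slack of Burley~\cite{Bur}, the exchange arguments of Koutsoupias and Papadimitriou~\cite{KP}, and the idea of Sitters and Stougie~\cite{SS} that cheap solutions which are far apart certify an easier instance. \cref{follow} adapts the potential argument used in~\cite{GSU} to translate between their two problems.

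\subparagraph{Growing trees.} Our algorithm for MSS plays a version of the evolving tree game of Bubeck, Coester and Rabani~\cite{BCR22}. The closest result to \cref{mss} is the $O(\log^2w)$ ratio of Bai, Coester and Cosson~\cite{BCC} for unweighted layered graphs of width $w$. Both papers use entropy, where we use a power mean.

\subparagraph{Paper organization.} \cref{prelim} defines MSS. \cref{reduction} gives the reductions in both directions and proves \cref{lower}. \cref{sec:mss} gives the algorithm for MSS and proves \cref{upper}.

\section{Preliminaries}\label{prelim}

An MSS instance consists of a metric space $(\mM,D)$, an initial state $M_0$, and finite nonempty sets $F_1,F_2,\ldots\subseteq\mM$. When $F_i$ is revealed, the algorithm moves to a state in $F_i$ and pays the distance. The \emph{width} is the largest size of a set $F_i$, and we put $F_0=\{M_0\}$. The \emph{work function} is given by
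\[
w_0(Y)=D(M_0,Y),\qquad w_i(Y)=\min_{Z\in F_i}\{w_{i-1}(Z)+D(Z,Y)\}.
\]
It is $1$-Lipschitz and non-decreasing in $i$, and $w_i=w_{i-1}$ on $F_i$. Its final minimum is the optimal cost. The \emph{extended cost} of step $i$ is
\[
\nabla_i=\max_{Y\in F_{i-1}}\min_{Z\in F_i}\bigl\{w_i(Z)+\tfrac12D(Y,Z)-w_{i-1}(Y)\bigr\}\ \ge 0 .
\]

We use one result without proof, and only for \cref{lower}. It is the lower bound of~\cite{BCR23} for layered graph traversal, which is equivalent to MSS of the same width~\cite{FFK}.

\begin{theorem}[\cite{BCR23}]\label{bcr}
For every $w$ there is a metric space on which every randomized algorithm for MSS of width $w$ has competitive ratio $\Omega(w^2)$.
\end{theorem}

\section{Reduction between $k$-Taxi and MSS}\label{reduction}

We first describe the encoding and two tools for modifying schedules. We then bound the extended cost and give the two reductions. Throughout, $k\ge2$.

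\subsection{Encoding and Properties of $k$-Taxi}

Let $(V,d)$ be the metric, $C_0$ the initial configuration, and $(s_t,e_t)$ for $1\le t\le m$ the requests. A configuration is a finite multiset of points. We identify it with a vector, and a point with its unit vector. For a finitely supported real vector $u$ with coordinate sum zero, let $\|u\|$ be the minimum cost of transporting its positive part to its negative part. This is a norm. We write $D(X,Y)=\|X-Y\|$; for configurations of equal size, this is the cost of a min-cost perfect matching between them.

\emph{Time $t$} is the period between requests $t$ and $t+1$. A \emph{$j$-schedule} on an interval $(u,v]$ of requests serves them in order with $j$ taxis. It may make arbitrary paid moves at the times $u,\ldots,v$, and may start anywhere unless we say otherwise.

\begin{definition}
Let $R_t=\sum_{u\le t}(e_u-s_u)$. The \emph{state} of a configuration $X$ at time $t$ is $X-R_t$. Let $\mM$ be the set of finitely supported integer vectors with coordinate sum $k$, with the metric $D$.
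\end{definition}

\begin{observation}\label{state}
A ride does not change the state. Hence the distance between two states of a schedule is at most the cost that it pays between them.
\end{observation}

Our first tool moves one schedule into the slots provided by another.

\begin{lemma}\label{follow}
Let $B$ be a schedule on $(u,v]$ from $X$ to $X'$, with any number of taxis, and let $K$ be a multiset of points. Let $A$ be a $k$-schedule on $(u,v]$ whose initial configuration is contained in $K+X$. Then there is a $k$-schedule $A'$ with the same initial and final configurations as $A$ that visits a configuration contained in $K+X'$ at time $v$, and $\cost(A')\le\cost(A)+2\cost(B)$.
\end{lemma}

\begin{proof}
Regard the points of $K$ as fixed slots and the taxis of $B$ as moving slots. The taxis of $A'$ occupy distinct slots and move with them. Let $\phi$ be the distance between the current configurations of $A$ and $A'$, which is initially zero. A move of $A$ of length $\ell$ increases $\phi$ by at most $\ell$. A move of $B$ of length $\ell$ increases $\cost(A')+\phi$ by at most $2\ell$.

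When a request at $s$ is served, $A$ has a taxi at $s$, and the serving slot of $B$ is at $s$. If this slot is empty, $A'$ fills it with the taxi that is matched to $A$'s taxi at $s$ in a min-cost matching. This decreases $\phi$ by at least the cost of the move. The ride leaves $\phi$ unchanged. At the end, $A'$ is inside $K+X'$, and it pays $\phi$ to reach the final configuration of $A$.
\end{proof}

\subparagraph{Checkpoints and flows.} A \emph{checkpoint} is a multiset $K$ of at least $k$ points. A schedule \emph{respects} it at a given time if it visits a configuration contained in $K$ at that time. Requests and checkpoints are called \emph{events}.

In the analysis we restrict $V$ to the finitely many points of the instance. Schedules for a sequence of events are then the integer flows in the following network. There is a copy of $V$, called a layer, before the first event and after each event. Within a layer, there are uncapacitated arcs of cost $d(x,y)$ between all pairs. Each point $x$ has a free arc to its copy in the next layer. Its capacity is $K(x)$ across a checkpoint $K$, and infinite across a request. A request $(s,e)$ puts a unit demand at $s$ in the layer before it, and a unit supply at $e$ in the layer after it. The initial and final configurations are supplies in the first layer and demands in the last.

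We use the standard decomposition of the difference $F'-F$ of two flows into unit cycles and unit paths from its sources to its sinks. These traverse an arc forwards only where $F'>F$, and backwards only where $F'<F$. \emph{Transferring} some of the paths means subtracting them from $F'$ and adding them to $F$. Both results lie between $F$ and $F'$ on every arc, so they satisfy the capacities. Their total cost is unchanged.

\begin{lemma}\label{exchange}
Let $T$ and $S$ be $j$-schedules for the same nonempty sequence of events, from $Y_0$ to $Y$ and from $Z_0$ to $Z$ respectively. At least one of the following holds.
\begin{enumerate}
\item[(i)] There are a $(j-1)$-schedule that starts in $Y_0-p$ for some $p\in Y_0$, and a $(j+1)$-schedule, whose total cost is $\cost(T)+\cost(S)$.
\item[(ii)] There are $\alpha\in[0,\cost(T)]$ and $\beta\in[0,\cost(S)]$ such that $D(Y,Z)\le\alpha+\beta$, and some schedule from $Z_0$ to $Y$ costs $\cost(S)+\alpha-\beta$.
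\end{enumerate}
\end{lemma}

\begin{proof}
All sources and sinks of $T-S$ are in the first and last layers. If a path runs from the first layer to the last, transferring it gives (i). Otherwise every path that ends in the last layer also starts there. This layer has equally many sources and sinks, so these paths transport $Z$ to $Y$. Let $\alpha$ and $\beta$ be the total lengths of their forward and backward arcs. Transferring them gives (ii).
\end{proof}

\subsection{Bounding the Extended Cost}

A \emph{history} is an initial configuration of $k$ taxis followed by events and \emph{retirements}. A retirement at $p$ is a unit demand at $p$ in the current layer. The work function $w(X)$ of a history is the minimum cost of a flow for it that ends in the configuration $X$. A retirement at $p$ turns $w$ into $w(\cdot+p)$. Define the extended cost of a pick-up at $s$ and the \emph{slack} of a configuration $Y$ by
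\begin{align*}
\nabla(w,s)&=\max_X\min_{x\in X}\bigl\{w(X-x+s)+\tfrac12d(x,s)-w(X)\bigr\},\\
\sigma(w,Y)&=\max_Z\bigl\{w(Y)-w(Z)+\tfrac12D(Y,Z)\bigr\}.
\end{align*}
The slack is non-negative and $\frac32$-Lipschitz in $Y$.

\begin{claim}\label{mono}
(a) If $s\in Y$, then $\nabla(w,s)\le\sigma(w,Y)$. (b) Suppose that $w$ has at least two taxis, and that $w'$ is obtained by inserting one more retirement anywhere in its history. Then $\nabla(w,s)\le\nabla(w',s)$.
\end{claim}

\begin{proof}
In (a), put $w'=w$. In both cases, for all $X$ and $Y'$ of the appropriate sizes there is an $x\in X$ with
\begin{equation}\label{swap}
w(X-x+s)-w(X)\le w'(Y'+s)-w'(Y'+x).
\end{equation}
If $s\in X$, take $x=s$. Otherwise let $F$ and $F'$ be optimal flows for $w(X)$ and $w'(Y'+s)$. The point $s$ of the last layer is a sink of $F'-F$, and every source is a point of $X$ in the last layer. Transferring a path that ends at $s$ proves~\eqref{swap}.

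Taking $Y'=Y-s$ gives (a). For (b), choose $Y'$ to minimize $w'(Y'+s)-\frac12\sum_{y\in Y'}d(y,s)$. Given $X$, take $x$ from~\eqref{swap} and put $Y=Y'+x$. By the choice of $Y'$, the minimum of $w'(Y-y+s)+\frac12d(y,s)$ over $y\in Y$ is attained at $y=x$. Therefore
\[
\nabla(w',s)\ge w'(Y'+s)+\tfrac12d(x,s)-w'(Y'+x)\ge w(X-x+s)+\tfrac12d(x,s)-w(X).\qedhere
\]
\end{proof}

\begin{lemma}\label{ext}
Let $w_0$ be the work function of a history with $j$ remaining taxis, and let $w_t$ be the work function after $t$ further events. Let $T$ be a $j$-schedule for these events that starts in $Y_0$. The sum of $\nabla(w_{t-1},s)$ over those events $t$ that are requests $(s,e)$ is at most $10^j(\cost(T)+\sigma(w_0,Y_0))$.
\end{lemma}

\begin{proof}
We prove the bound by induction on $j$, with the factor $E_j\le10^j$ defined by $E_0=0$ and $E_j=10E_{j-1}+5$. If $j=0$, there are no requests.

Let $T_t$ be the part of $T$ up to event $t$, ending in $Y_t$, and let $\sigma_t=\sigma(w_t,Y_t)$. Take a configuration $Z$ that attains $\sigma_t$, and a schedule $S_t$ from some $Z_0$ to $Z$ with $w_t(Z)=w_0(Z_0)+\cost(S_t)$. We have $w_t(Y_t)\le w_0(Y_0)+\cost(T_t)$. By \cref{state}, $D(Y_t,Z)\le D(Y_0,Z_0)+\cost(T_t)+\cost(S_t)$. Hence
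\begin{equation}\label{slack}
0\le\sigma_t\le\sigma_0+\tfrac32\cost(T_t)-\tfrac12\cost(S_t).
\end{equation}

The first \emph{phase} ends at the first $t\ge1$ for which $T_t$ and $S_t$ satisfy (ii) of \cref{exchange}, or at the last event if there is no such $t$. If $t>1$, then (i) holds for $t-1$. Thus some $(j-1)$-schedule from $Y_0-p$ handles the first $t-1$ events, and by~\eqref{slack} it costs at most $4\cost(T_t)+2\sigma_0$. Retire a taxi at $p$ before the first event. The slack of $Y_0-p$ in $w_0(\cdot+p)$ is at most $\sigma_0$. By \cref{mono}(b) and induction, the first $t-1$ events contribute at most $4E_{j-1}(\cost(T_t)+\sigma_0)$.

If event $t$ is a request, apply \cref{mono}(a) to the configuration in which $T$ picks it up. By~\eqref{slack} for $t-1$ and the Lipschitz property, it contributes at most $\sigma_0+\frac32\cost(T_t)$. So the phase contributes at most $(4E_{j-1}+2)(\cost(T_t)+\sigma_0)$.

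If events remain, then (ii) gives $\sigma_t\le(\alpha-\beta)+\frac12(\alpha+\beta)\le\frac32\cost(T_t)$, and we start the next phase from $w_t$ and $Y_t$. The sum over all phases is at most $(4E_{j-1}+2)(\frac52\cost(T)+\sigma_0)$.
\end{proof}

Let $\REF$ be the following generalized work function algorithm, run without checkpoints. In configuration $X$, it serves request $t$ with a taxi $x\in X$ that minimizes $w_{t-1}(X-x+s_t)+\frac12d(x,s_t)$. Let $r_t$ be its cost for this request.

\begin{corollary}\label{ref}
$\sum_tr_t\le2\cdot10^k\,\OPT$.
\end{corollary}

\begin{proof}
The next configuration $X'$ satisfies $w_t(X')+\frac12r_t\le w_{t-1}(X)+\nabla(w_{t-1},s_t)$. Sum over $t$ and apply \cref{ext} to an optimal schedule, noting that $\sigma(w_0,C_0)=0$.
\end{proof}

\subsection{Construction of the Checkpoints}

We may assume that $s_1\notin C_0$. Indeed, initial requests at occupied points can be served for free, and by \cref{state} the optimum of the remaining instance is at most $\OPT$.

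\subparagraph{Weights.} Let $\theta_t$ be the optimal cost of the first $t$ requests. Request $t$ has the positive weight
\[
a_t=(\theta_t-\theta_{t-1})+10^{-k}r_t+2^{-t}\theta_1,
\]
which is known when it arrives. For a set $I$ of requests, $|I|$ denotes its \emph{weight}. The total weight $\tau$ is at most $4\OPT$. For an interval $I$, let $c_j(I)$ be the minimum cost of a $j$-schedule on $I$; thus $c_0(I)=\infty$ if $I$ is nonempty. Restricting optimal schedules to subintervals shows that
\begin{equation}\label{super}
c_k(I)\le|I|,\qquad c_j(I)\ge\sum_ic_j(I_i)\quad\text{for disjoint intervals }I_i\subseteq I.
\end{equation}
All schedules that we choose use only points seen so far. We fix the constants
\[
\kappa=3k^2,\quad \varepsilon=10^{-2},\quad \delta=10^{-4},\quad \xi=\frac{\delta}{8\kappa},\quad \eta=\frac{\delta^2}{320\kappa^2},\quad G=\Bigl\lceil\frac{k+2}{\eta}\ln\bigl((k+2)10^k\bigr)\Bigr\rceil .
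\]
Note that $G=O(k^6)$.

\subparagraph{Levels and marks.} There are $2G+1$ \emph{levels}. Each request is offered to levels $1,2,\ldots$ until one of them \emph{marks} it. A \emph{block} of level $h$ is a maximal interval of requests that are not marked by levels $1,\ldots,h-1$. A level starts afresh on each of its blocks.

Suppose that a level marks $t$ in a block whose first request is $b+1$. It then supplies a configuration $X_t$ of at most $k$ points, a time $\pi(t)<t$, and a schedule $B_t$ on $(\pi(t),t]$ that ends in $X_t$. There are two kinds of marks.
\begin{itemize}
\item For a \emph{restart}, $\pi(t)=b$ and $B_t$ may start anywhere.
\item For a \emph{link}, $\pi(t)$ is the previous mark of this level in the block, and $B_t$ starts in $X_{\pi(t)}$.
\end{itemize}
The checkpoint at time $t$ is $K_t=K_b+X_t$, where $K_0=C_0$. It has at most $(2G+2)k=O(k^7)$ points.

The last level marks every request offered to it. Here $B_t$ is the move of $\REF$ and $\pi(t)=t-1$, so the first mark of a block is a restart and the others are links.

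The even levels are \emph{grid levels}. A grid level marks the first request of its block. It marks a later request if the prefix of the block that ends with this request weighs at least $1+\xi$ times as much as the previously marked prefix. Every mark is a restart, and $B_t$ is an optimal $k$-schedule on the prefix.

The remaining levels are \emph{tracking levels}, which need one more definition.

\subparagraph{Corners and dense intervals.} Given a nonempty interval $P$, put $\gamma_j=c_j(P)/|P|$. Its \emph{corner} is the largest $J\in\{1,\ldots,k\}$ with $\gamma_{J-1}+\gamma_{J+1}\ge2\gamma_J+1$. It exists because $\gamma_0=\infty$. Since $\gamma_k\le1$, maximality gives $\gamma_j-\gamma_{j+1}\le k-j+1$ for $J\le j\le k$. Hence $\gamma:=\gamma_J\le k^2$. Set
\[
g_{J-1}=2\gamma+1-\gamma_{J+1},\qquad g_J=\gamma,\qquad g_{J+1}=\gamma_{J+1}.
\]
For these three indices, $0\le g_j\le\min\{\gamma_j,\kappa\}$. The \emph{deficit} of an interval $W$ is $\dfc_j(W)=g_j|W|-c_j(W)$. A nonempty $W$ is \emph{dense} if $\dfc_j(W)\le\varepsilon|W|$ for all three indices. In particular, $P$ is dense. Let $X(W)$ be the final configuration of a fixed optimal $J$-schedule on $W$.

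\begin{claim}\label{rigid}
If $W$ is dense, then every $J$-schedule on $W$ of cost at most $(\gamma+\frac14)|W|$ ends within distance $\kappa|W|$ of $X(W)$.
\end{claim}

\begin{proof}
This schedule and the optimal one together cost at most $(2\gamma+\frac12)|W|\le\kappa|W|$. On the other hand, $c_{J-1}(W)+c_{J+1}(W)\ge(2\gamma+1-2\varepsilon)|W|$. So (i) of \cref{exchange} fails, and (ii) gives the claim.
\end{proof}

Algorithm~\ref{track} describes a tracking level. Some of the configurations $X(W)$ may be far from every good schedule. The auxiliary real vector $z$ moves at bounded speed, which limits the harm that they can do.

\begin{algorithm}[h]
\caption{A tracking level on one block}\label{track}
When request $t$ is offered:
\begin{enumerate}
\item Suppose that $t$ is the first request of the block, or that the prefix ending with $t$ weighs at least twice as much as the prefix at the previous restart. Let $P$ be the prefix ending with $t$, and recompute $J$ and the $g_j$ from $P$. Mark $t$ as a restart, with $X_t=X(P)$ and the optimal $J$-schedule on $P$ as $B_t$. Set $z\gets X_t-R_t$ and $W\gets\varnothing$.
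\item Otherwise append $t$ to $W$. If $W$ is now dense, call it a \emph{segment} and do the following.
\begin{enumerate}
\item Move $z$ in a straight line towards $X(W)-R_t$, until it arrives or has moved by $100\kappa|W|$.
\item Let $u$ be the previous mark of this level. If $z$ has arrived, and some $J$-schedule on $(u,t]$ from $X_u$ to $X(W)$ costs at most $300\kappa|(u,t]|$, mark $t$ as a link with this schedule.
\item Set $W\gets\varnothing$.
\end{enumerate}
\end{enumerate}
\end{algorithm}

Within a block, the prefixes at restarts grow geometrically and the intervals of links are disjoint. This gives the following bound.

\begin{observation}\label{levelcost}
Let $U$ be a prefix of a block of some level. The sum of $\cost(B_t)+|(\pi(t),t]|$ over the marks $t\in U$ of that level is $O(k^2)|U|$ for a tracking or grid level, and at most $(10^k+1)|U|$ for the last level.
\end{observation}

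\subsection{Progress of the Levels}

We now show that very little weight reaches the last level. For $\ell>0$ and $c\ge0$, and for an interval $U$, define
\[
\varphi(\ell,c)=\frac{\ell c}{c+\kappa\ell},\qquad \Phi(U)=|U|+\sum_{j=1}^{k+1}\varphi\bigl(|U|,c_j(U)\bigr).
\]
Then $|U|\le\Phi(U)\le(k+2)|U|$. The function $\varphi$ is non-decreasing in both arguments, concave and homogeneous, and hence superadditive.

\begin{claim}\label{gain}
If $c/\ell\le y-\zeta$ and $c'/\ell'\ge y$, where $\zeta\ge0$ and $y\le\kappa$, then
\[
\varphi(\ell+\ell',c+c')-\varphi(\ell,c)-\varphi(\ell',c')\ge\frac{\min\{\ell,\ell'\}\,\zeta^2}{16\kappa^2}.
\]
\end{claim}

\begin{proof}
Put $x=c/\ell$. By concavity, the left side is non-decreasing in $c'$ as long as $c'/\ell'\ge x$. So we may take $c'/\ell'=y$. The left side then equals
\[
\frac{\kappa\ell\ell'(y-x)^2}{(x+\kappa)(y+\kappa)\bigl(\ell(x+\kappa)+\ell'(y+\kappa)\bigr)}\ge\frac{\ell\ell'\zeta^2}{8\kappa^2(\ell+\ell')}.\qedhere
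\]
\end{proof}

A \emph{round} consists of a tracking level and the following grid level. Given a block $U$ of the tracking level, its \emph{pieces} are the maximal subintervals that neither level marks.

\begin{lemma}\label{progress}
The sum of $\Phi$ over the pieces of $U$ is at most $\Phi(U)-\eta|U|$.
\end{lemma}

\begin{proof}
By~\eqref{super} and superadditivity, no term of $\Phi$ increases when $U$ is replaced by its pieces. The first term drops by the weight of the marks. We may therefore assume that the marks of both levels weigh at most $\eta|U|$.

Call a maximal interval of $U$ without a restart of the tracking level a \emph{run}. The part of $U$ before the third-last restart, if there is one, weighs at most $|U|/4$. So some run $I$ has $|I|\ge|U|/5$. Let $P$ be the prefix of $U$ that precedes $I$, and let $Q=P\cup I$. Then
\[
|I|\le|P|,\qquad |Q|\le5|I|,
\]
and the parameters $J,\gamma,g_j$ in force during $I$ are those of $P$. We show that one of two cases holds.
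\begin{enumerate}
\item[(A)] $c_J(Q)>(\gamma+\delta)|Q|$.
\item[(B)] For some $j\in\{J-1,J,J+1\}$, there are subintervals of $I$, each inside a different block of the grid level, whose deficits $\dfc_j$ sum to at least $\delta|Q|$.
\end{enumerate}

\subparagraph{Most segments are good.} Suppose that both cases fail. The run $I$ consists of segments $W_1,W_2,\ldots$ and a remainder $W_*$ that is empty or not dense. The tracking level has no mark in $W_*$, so all three deficits of $W_*$ are below $\delta|Q|$. It follows that $|W_*|\le(\delta/\varepsilon)|Q|\le0.05|I|$.

Let $B$ be an optimal $J$-schedule on $Q$. Then $\cost(B)\le(\gamma+\delta)|Q|\le5\kappa|I|$. Cut $B$ immediately after each request, and let $B(W)\ge c_J(W)$ be its cost on an interval $W$. The numbers
\[
B(P)-\gamma|P|\qquad\text{and}\qquad B(W_i)-(\gamma-\varepsilon)|W_i|\quad(i\ge1)
\]
are non-negative. Since $B(W_*)\ge\gamma|W_*|-\delta|Q|$, their sum is at most $2\delta|Q|+\varepsilon|I|\le2\varepsilon|I|$. Call a segment \emph{good} if $B(W_i)\le(\gamma+\frac14)|W_i|$, and \emph{bad} otherwise. The bad segments weigh at most $0.08|I|$. Moreover, $B(P)\le(\gamma+\frac14)|P|$.

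\subparagraph{The vector $z$ usually arrives.} Let $\Delta_i$ be the distance between $z$ and the state of $B$ after $W_i$ has been processed. Let $\Delta_0$ be this distance after $P$. By \cref{rigid}, $\Delta_0\le\kappa|P|\le4\kappa|I|$, and in a good segment the target of $z$ is within $\kappa|W_i|$ of the state of $B$. Hence
\[
\Delta_i\le\begin{cases}
\Delta_{i-1}+B(W_i)+100\kappa|W_i|&\text{if $W_i$ is bad},\\
\kappa|W_i|&\text{if $W_i$ is good and $z$ arrives},\\
\Delta_{i-1}+B(W_i)+2\kappa|W_i|-100\kappa|W_i|&\text{if $W_i$ is good and $z$ does not arrive}.
\end{cases}
\]
Summing over $i$ shows that the segments of the third kind weigh at most
\[
0.08|I|+\frac{\Delta_0+\cost(B)+2\kappa|I|}{100\kappa}\le0.19|I|.
\]

\subparagraph{Most segments end in a mark.} Consider a segment $W_i$ of the second kind whose last request is not marked by the tracking level. Let the previous mark be at the end of $W_h$, with $h=0$ for the end of $P$, and put $H=W_{h+1}\cup\dots\cup W_i$. At that mark, $z$ was the state of the marked configuration. We have $\Delta_i\le\kappa|H|$ and $\Delta_h\le\Delta_i+100\kappa|H|+B(H)$. One possible link moves to $B$, follows it, and moves to $X(W_i)$. It costs
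\[
\Delta_h+B(H)+\Delta_i\le102\kappa|H|+2B(H).
\]
As no link was made, $B(H)\ge50\kappa|H|$. For each $h$, take the longest such $H$. These intervals are disjoint and cover all the segments under consideration, which therefore weigh at most $\cost(B)/(50\kappa)\le0.1|I|$.

So the segments that end in a mark weigh at least $0.58|I|$. Removing the last request from each leaves weight at least $|I|/2$. The shortened segments lie in different blocks of the grid level. None of them is dense, because a segment ends as soon as it is dense. Hence, for one of the three indices $j$, those with $\dfc_j(W)>\varepsilon|W|$ weigh at least $|I|/6$. Their deficits sum to at least $\varepsilon|I|/6\ge\delta|Q|$. This is (B), a contradiction.

\subparagraph{The drop in Case (A).} Apply \cref{gain} to the pairs $(|P|,c_J(P))$ and $(|I|,c_J(Q)-c_J(P))$, with $y=\gamma+\delta$ and $\zeta=\delta$. By~\eqref{super}, these pairs dominate the total weight and cost of the pieces in $P$ and in $I$ respectively. All other pieces are disjoint from $Q$. By superadditivity, term $J$ of $\Phi$ drops by at least $\delta^2|I|/(16\kappa^2)\ge\eta|U|$.

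\subparagraph{The drop in Case (B).} Here $j\ge1$, since $\dfc_0$ is never positive. Consider the pieces contained in the given intervals. Let $\ell$ be their total weight, and $c$ the sum of their costs $c_j$. Each interval meets at most two other pieces, and a piece weighs at most $\xi$ times its block of the grid level. So passing from the intervals to these pieces loses weight at most $2\xi|Q|+\eta|U|$, and it does not increase the cost. Therefore
\[
g_j\ell-c\ge\delta|Q|-\kappa(2\xi+5\eta)|Q|\ge\delta|Q|/2.
\]
Apply \cref{gain} to $(\ell,c)$ and $(|P|,c_j(P))$, with $y=g_j$ and $\zeta=\delta|Q|/(2\ell)$. We have $\ell\le|I|\le|P|$. By~\eqref{super} and superadditivity for the other pieces, term $j$ of $\Phi$ drops by at least
\[
\frac{\delta^2|Q|^2}{64\kappa^2\ell}\ge\frac{\delta^2|I|}{64\kappa^2}\ge\eta|U|.\qedhere
\]
\end{proof}

\begin{corollary}\label{total}
$\sum_t\cost(B_t)=O(k^7)\,\OPT$.
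\end{corollary}

\begin{proof}
Let $u_r$ be the weight that is unmarked after $r$ rounds, and let $\Phi_r$ be the sum of $\Phi$ over the blocks that it forms. Then $u_r\le\Phi_r\le(k+2)u_r$, and $\Phi_{r+1}\le\Phi_r-\eta u_r$ by \cref{progress}. Hence
\[
\sum_{r<G}u_r\le\frac{(k+2)\tau}{\eta}=O(k^5)\tau,\qquad u_G\le(k+2)\Bigl(1-\frac{\eta}{k+2}\Bigr)^G\tau\le10^{-k}\tau .
\]
Now apply \cref{levelcost} to every block.
\end{proof}

\subsection{From $k$-Taxi to MSS}

The intervals of the marks are nested in the following sense:
\begin{equation}\label{nested}
\pi(t)<t'<t\quad\text{implies}\quad\pi(t')\ge\pi(t).
\end{equation}
Indeed, if $t'$ is marked by the same level as $t$, then $t$ is a restart. Otherwise $t'$ is marked by a later level, whose block lies inside $(\pi(t),t)$.

\begin{lemma}\label{enforce}
Suppose that $\pi(t)\ge u$ for all $t\in(u,v]$. Every $k$-schedule on $(u,v]$ that starts inside $K_u$ can be made to respect $K_t$ for all $t\in(u,v]$, with the same initial and final configurations, at an additional cost of at most $2\sum_{t\in(u,v]}\cost(B_t)$.
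\end{lemma}

\begin{proof}
We use induction on $v-u$. First apply the induction hypothesis to $(u,\pi(v)]$, so that the schedule visits a configuration inside $K_{\pi(v)}$. Starting from this visit, apply \cref{follow} on $(\pi(v),v]$ with $B=B_v$ and $K=K_v-X_v$. Its hypothesis holds, since $K_{\pi(v)}$ equals $K$ for a restart and $K+X_{\pi(v)}$ for a link. The schedule now respects $K_v$. Finally, by~\eqref{nested} we can apply the induction hypothesis to $(\pi(v),v-1]$. This leaves the visits at times $\pi(v)$ and $v$ intact.
\end{proof}

\subparagraph{Construction of the MSS instance.} The metric is $(\mM,D)$ and the initial state is $C_0$. When request $t$ arrives, we issue the two sets
\begin{align*}
F_{2t-1}&=\{X+s_t-R_{t-1}\mid X\subseteq K_{t-1}\text{ has $k-1$ points}\},\\
F_{2t}&=\{X-R_t\mid X\subseteq K_t\text{ has $k$ points}\}.
\end{align*}
Since $X+s_t-R_{t-1}=X+e_t-R_t$, a solution of this instance translates online into a $k$-schedule of the same cost that respects the checkpoints. Conversely, a schedule that respects the checkpoints can postpone its moves so that only the serving taxi moves between a checkpoint and the next pick-up. Hence, on states of configurations, the work function of the instance equals that of the history with checkpoints.

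\begin{theorem}\label{red}
This instance has width $2^{O(k\log k)}$. Its optimum $\OPT^*$ satisfies $\OPT\le\OPT^*\le O(k^7)\,\OPT$, and $\sum_i\nabla_i\le2^{O(k)}\OPT^*$.
\end{theorem}

\begin{proof}
The width follows from the size of the checkpoints. The upper bound on $\OPT^*$ follows from \cref{enforce} on $(0,m]$ and \cref{total}. By \cref{ext}, the odd steps have total extended cost at most $10^k\OPT^*$.

For step $2t$, take any schedule on $(0,t]$ that respects $K_1,\ldots,K_{t-1}$, and apply \cref{enforce} on $(\pi(t),t]$. This shows that imposing $K_t$ raises the work function of every configuration by at most $2\sum_{t'\in(\pi(t),t]}\cost(B_{t'})$. The same quantity therefore bounds $\nabla_{2t}$.

The level of $t$ contributes to this sum either the single link $t$, or its marks in the prefix $(\pi(t),t]$ of its block. The later levels contribute whole blocks inside $(\pi(t),t]$. By \cref{levelcost} and the cost bound on a single link, $\nabla_{2t}\le O(Gk^2+10^k)\,|(\pi(t),t]|$. By \cref{levelcost} again, $\sum_t|(\pi(t),t]|\le O(Gk^2+10^k)\,\tau$.
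\end{proof}

\subsection{From MSS to $k$-Taxi}

\begin{proof}[Proof of \cref{lower}]
Take an MSS instance $F_1,F_2,\ldots$ of width $w=\lfloor(k+1)/2\rfloor$ on a metric $(V,d)$. Place $k$ taxis and $k+1$ slots at its initial point, and divide the slots into two groups of size at least $w$. When $F_i$ arrives, move the slots of the first group one by one to points of $F_i$, covering all of $F_i$. Then do the same with the second group. Whenever a slot moves from $s$ to $e$, issue the request $(s,e)$. The requests depend only on the MSS instance.

Let $x_0,x_1,\ldots$ be an MSS solution. An offline schedule fills all slots but one. While the first group moves, the empty slot is in the second group, at $x_{i-1}$. The schedule then pays $d(x_{i-1},x_i)$ to empty a slot of the first group at $x_i$ instead. After the second group has moved, it switches for free to an empty slot of the second group at $x_i$. So the $k$-taxi optimum is at most the MSS optimum.

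Conversely, the slots form a $(k+1)$-schedule $B$ of cost zero. The construction in \cref{follow} is online. With $K$ empty, it turns any $k$-taxi algorithm into one that occupies $k$ of the slots and costs no more. The empty slot never takes part in a ride, so its location moves by at most this cost in total. After the requests for $F_i$, it lies in $F_i$. This is an online algorithm for MSS, and \cref{bcr} applies.
\end{proof}

\section{MSS with Bounded Extended Cost}\label{sec:mss}

In this section, $\OPT$ is the optimum of the MSS instance.

\begin{theorem}\label{mss}
For all $N,\Gamma\ge2$, there is a randomized online algorithm whose expected cost is $O(\log^2(N\Gamma))\,\OPT$ on every MSS instance of width at most $N$ with $M_0\notin F_1$ and $\sum_i\nabla_i\le\Gamma\cdot\OPT$.
\end{theorem}

We first show how to traverse a growing tree at a cost that depends only weakly on its total length. We then construct a suitable tree from the instance.

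\subsection{Traversing a Growing Tree}

A \emph{growing tree} starts as a single root. In each step, every leaf receives one or more children through edges of positive length. Then some, but not all, of the new leaves are deleted, together with the branches that no longer lead to a leaf.

\begin{lemma}\label{tree}
Suppose that there are never more than $N$ leaves, and let $p\ge\max\{2,\ln N\}$. One can maintain online a random leaf whose expected total movement is $O(p^2)(h+Ne^{-p}\Lambda)$. Here $h$ is the smallest distance from the root to a final leaf, and $\Lambda$ is the total length of all edges ever created.
\end{lemma}

\begin{proof}
We make the tree binary by suppressing nodes with one child and inserting internal edges of length zero. The root keeps a single child $o$. Let $\ell_v$ be the length of the edge above $v$. For a leaf, put $\rho_v=\ell_v>0$. For a node $u$ with children $v,v'$, put
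\[
\rho_u=\ell_u+(\rho_v^{-p}+\rho_{v'}^{-p})^{-1/p},\qquad q_v=\frac{\rho_v^{-p}}{\rho_v^{-p}+\rho_{v'}^{-p}} .
\]
We choose a leaf by descending from $o$ with the probabilities $q_v$. Let $x_v$ be the probability of passing through $v$. Consecutive distributions are coupled optimally, so it suffices to bound their transportation distance. The potential $\rho_o$ is non-decreasing in all edge lengths, and is at most the distance from the root to any leaf.

\subparagraph{Distances in a subtree.} We have $\rho_u=\ell_u+q_v^{1/p}\rho_v$ for either child $v$. Unrolling this along a path shows that a leaf $f$ below $v$ is at distance at most $\rho_v(x_f/x_v)^{-1/p}$ from the parent of $v$. The expected distance to a random leaf below $v$ is thus at most
\begin{equation}\label{height}
\rho_v\sum_f(x_f/x_v)^{1-1/p}\le\rho_vN^{1/p}\le e\rho_v .
\end{equation}

\subparagraph{Growing one edge.} Let the edge of a leaf $f$ grow at unit rate. For $v$ on the path to $f$, with parent $u$ and sibling $v'$, differentiation gives
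\[
\dot\rho_v=(x_f/x_v)^{1+1/p},\qquad \dot q_v=-p\,q_vq_{v'}\dot\rho_v/\rho_v,\qquad \dot\rho_o=x_f^{1+1/p}.
\]
Following the leaf costs $x_f$ per unit of growth. In addition, mass moves at rate $x_u|\dot q_v|$ from the distribution below $v$ to the distribution below $v'$. By~\eqref{height} and $\rho_{v'}/\rho_v\le q_{v'}^{-1/p}$, this costs at most
\[
x_u|\dot q_v|\cdot e(\rho_v+\rho_{v'})\le2ep\,x_f\,(x_f/x_v)^{1/p}q_{v'}^{1-1/p}.
\]
There are fewer than $N$ such nodes $v$, and $q^{1-1/p}\le e(q+1/N)$ for $q\in[0,1]$. Put $y_v=\ln(x_v/x_f)$. Since $y_u-y_v=\ln(1/q_v)\ge q_{v'}$, the intervals $[y_v,y_v+q_{v'})$ are disjoint. Therefore
\[
\sum_v(x_f/x_v)^{1/p}q_{v'}\le e^{1/p}\int_0^\infty e^{-y/p}\,dy\le ep .
\]
So the total rate of cost is $O(p^2)x_f$. As $x_f\le e\,x_f^{1+1/p}+e^{-p}$, it is at most $O(p^2)(\dot\rho_o+e^{-p})$.

\subparagraph{Adding leaves.} In each step we grow all new edges simultaneously and linearly from length zero. The probabilities inside each new subtree are constant by scale invariance, so the distribution changes continuously. The rates for different edges add up. Over all steps, the cost is $O(p^2)$ times the sum of $e^{-p}\Lambda$ and the increase of $\rho_o$.

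\subparagraph{Deleting leaves.} We delete leaves one at a time. To delete $f$, we let its edge grow to infinity. The distribution and $\rho_o$ converge to those of the tree without $f$, and the virtual extension only overestimates distances.

Let $H_u$ be the largest distance from the parent $u$ of $f$ to a leaf below $u$, before this growth. Until $\ell_f=3H_u$ we use the rate above. Afterwards $x_f\le(H_u/\ell_f)^p$, whose integral over $\ell_f\ge3H_u$ is at most $3H_ue^{-p}$. So the deletion costs $O(p^2)$ times the sum of $e^{-p}H_u$ and the increase of $\rho_o$.

The deletion removes the branching node $u$. All edges below $u$ were created in steps in which $u$ existed, and fewer than $N$ branching nodes exist in any step. Hence the values $H_u$ sum to at most $N\Lambda$. The total increase of $\rho_o$ is at most $h$, and the lemma follows.
\end{proof}

\subsection{Constructing the Tree}

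We maintain \emph{agents} at distinct states of $F_i$. They are the leaves of a tree whose nodes are labelled by states, and whose edge lengths are the distances between the labels. We write $L$ for an agent and also for its state, and $\dep(L)$ for its distance from the root. The invariant after step $i$ is
\begin{equation}\label{inv}
g(Y):=\min_L\{\dep(L)+2D(L,Y)\}\le8w_i(Y)\qquad\text{for all }Y\in\mM .
\end{equation}
It suffices to ensure this on $F_i$, because $g$ is $2$-Lipschitz and $w_i(Y)=w_i(Z)+D(Z,Y)$ for some $Z\in F_i$. Initially there is one agent, at $M_0$. Algorithm~\ref{agents} describes a step.

\begin{algorithm}[h]
\caption{Updating the tree when $F_i$ arrives}\label{agents}
\begin{enumerate}
\item Every agent $L$ \emph{moves}, along a new edge, to a state $Z\in F_i$ that minimizes $w_i(Z)+\frac12D(L,Z)$. Among agents at the same state, keep only one of smallest depth.
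\item While~\eqref{inv} fails, choose $Y\in F_i$ that maximizes $g(Y)-8w_i(Y)$, and \emph{create} an agent at $Y$. Attach it to a leaf of step $i-1$ that attained the minimum in $g(Y)$ at the end of that step. Delete any other agent at $Y$.
\end{enumerate}
\end{algorithm}

Suppose that an agent is created at $Y$ in step $i$, with an edge of length $b$ and with depth $\dep_0$. By the invariant for step $i-1$,
\begin{equation}\label{margin}
\dep_0+b\le8w_{i-1}(Y)\le8w_i(Y).
\end{equation}
So the invariant now holds at $Y$, and the loop ends after at most $N$ iterations. An agent that is deleted at $Y$ had depth above $8w_i(Y)$. Moreover, the choice of $Y$ gives
\begin{equation}\label{low}
w_i(Y)\le w_i(Z)+\tfrac14D(Y,Z)
\end{equation}
for all $Z\in F_i$, and hence for all $Z\in\mM$. The initial agent also satisfies~\eqref{low}.

\begin{lemma}\label{length}
The total length of all edges is $O(N^2)(\sum_i\nabla_i+\OPT)$.
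\end{lemma}

\begin{proof}
Consider an agent $L$ created as above. Suppose that it later moves a total distance $\mu$ and ends at $Z$ in step $i'$. By the definition of the extended cost, by~\eqref{low}, and since $w_{i'}\ge w_i$,
\[
\tfrac12\mu\le\sum_{i<r\le i'}\nabla_r+w_i(Y)-w_{i'}(Z)\le\sum_{i<r\le i'}\nabla_r+\tfrac14\mu .
\]
At most $N$ agents move in each step, so all moves together have length at most $4N\sum_r\nabla_r$.

It remains to bound the lengths $b$. Suppose first that $L$ is deleted, on meeting an agent $L'$ of no larger depth. Let $\nu$ be the total length of the moves of all agents during the lifetime of $L$.

If $L'$ existed when $L$ was created, then at that moment $\dep(L')+2D(L',Y)>8w_i(Y)\ge\dep_0+b$. Because of the later meeting, $D(L',Y)\le\nu$ and $\dep(L')\le\dep_0+\nu$. Hence $b\le3\nu$.

Otherwise $L'$ was created later, at some $Y'$ where the invariant failed. At that moment, by monotonicity of the work function, \eqref{low} and~\eqref{margin},
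\[
\dep(L)+2D(L,Y')>8w_i(Y')\ge8w_i(Y)-2D(Y,Y')\ge\dep_0+b-2D(Y,Y').
\]
Here $\dep(L)\le\dep_0+\nu$, and both distances are at most $\nu$. Hence $b\le5\nu$.

Each move is counted in $\nu$ for at most $N$ agents, so the deleted agents contribute at most $20N^2\sum_r\nabla_r$.

Finally, at most $N$ agents are never deleted. Apply~\eqref{low} to a minimizer $Z$ of $w_i$, and use $D(Y,Z)\le w_i(Y)+w_i(Z)$. This gives $w_i(Y)\le\frac53\OPT$, so $b=O(\OPT)$ by~\eqref{margin}.
\end{proof}

\begin{proof}[Proof of \cref{mss}]
Lengthen every edge of step $i$ by $2^{-i}\min w_1>0$, and perform the deletions at the end of the step. The result is a growing tree with at most $2N$ leaves, whose distances dominate the distances between the labels. By~\eqref{inv}, $h\le9\OPT$. By \cref{length}, $\Lambda=O(N^2\Gamma)\OPT$. Apply \cref{tree} with $p=\ln(8N^3\Gamma)$, and move to the label of the random leaf after each step.
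\end{proof}

\begin{proof}[Proof of \cref{upper}]
Run the algorithm of \cref{mss} on the instance of \cref{red}, with $N=2^{O(k\log k)}$ and $\Gamma=2^{O(k)}$. Its initial state is not in $F_1$, since $s_1\notin C_0$. The resulting online schedule has expected cost $O(k^2\log^2k)\,\OPT^*=O(k^9\log^2k)\,\OPT$.
\end{proof}

\section{Discussions and Open Problems}

We have shown that the randomized competitive ratio of $k$-taxi lies between $\Omega(k^2)$ and $O(k^9\log^2k)$. The exponent remains open. Against schedules that respect our checkpoints, the algorithm is $O(k^2\log^2k)$-competitive. Almost all of the gap therefore comes from the cost of the checkpoints, which we have not tried to optimize.

Our algorithm may keep exponentially many states, and it would be interesting to obtain a polynomial ratio in polynomial time per request. Finally, \cref{mss} uses nothing about taxis. It may turn exponential work function bounds into polynomial randomized ratios for other problems with a succinct encoding.

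\end{document}
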